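# Polynomially long intervals of cycle lengths in graphs of large chromatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\varepsilon>0$, every graph of sufficiently large chromatic number $k$ contains cycles of all lengths between $L^\varepsilon$ and $L$, for some $L=\Omega(\varepsilon^2k)$. This determines exactly which sequences of odd cycle lengths are forced by large chromatic number: they are the sequences for which $\log\sigma_{i+1}/\log\sigma_i$ is bounded. It also shows that the odd cycle lengths of a graph of infinite chromatic number have upper logarithmic density $1/2$. Finally, we determine the minimum harmonic sum of the odd cycle lengths of a $k$-chromatic graph up to an additive constant.

## 1. Introduction

Let $\mathcal C(G)$ be the set of cycle lengths of a graph $G$, and let $\mathcal C_{\rm odd}(G)$ be the set of odd ones. Write $[a,b]$ for the set of integers between $a$ and $b$. Erdős asked which cycle lengths must appear in a graph of infinite chromatic number (see [SV, §1.3]).

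### Previous results

Gyárfás [Gy2] proved that chromatic number $k+1$ forces $\lfloor k/2\rfloor$ distinct odd cycle lengths. Gao, Huo and Ma [GHM] showed that for $k\ge6$ it forces $k$ consecutive cycle lengths, unless some block is $K_{k+1}$. Kostochka, Sudakov and Verstraëte [KSV] found $\Omega(k^2\log k)$ consecutive lengths in triangle-free graphs. These theorems do not control where the interval lies, so they do not force a cycle length in a prescribed sparse set.

The strongest previous result in that direction is Liu and Montgomery's solution of the Erdős–Hajnal odd cycle problem [LM]; see also the survey [M]. They proved that a $k$-chromatic graph contains cycles of all odd lengths in some interval
$$[\ell,\ k^{1-o(1)}\ell].$$
Hence $\sum_{\ell\in\mathcal C_{\rm odd}(G)}1/\ell\ge(\frac12-o(1))\log k$.

Call a sequence *unavoidable* if every graph of sufficiently large chromatic number has a cycle whose length is in the sequence. By [LM], an increasing odd sequence is unavoidable if $\sigma_{i+1}\le C\sigma_i$ for all $i$. Sufficiently fast-growing odd sequences were known to be avoidable [SV].

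### New results

For fixed $k$, the endpoints of the Liu–Montgomery interval differ by a constant factor. We obtain an arbitrary power, and we obtain both parities.

**Theorem 1.** There is an absolute constant $c>0$ with the following property. For every $\varepsilon\in(0,1)$ and $k\ge k_0(\varepsilon)$, every graph $G$ of chromatic number $k$ satisfies $[L^\varepsilon,L]\subseteq\mathcal C(G)$ for some $L\ge c\varepsilon^2k$.

This gives a complete description of the unavoidable odd sequences.

**Theorem 2.** For odd integers $3\le\sigma_1<\sigma_2<\cdots$, the following are equivalent.

1. The sequence is unavoidable.
2. Every graph of infinite chromatic number has cycles of length $\sigma_i$ for infinitely many $i$.
3. There is a constant $C$ with $\sigma_{i+1}\le\sigma_i^{\,C}$ for all $i$.

For example, the Fermat numbers $2^{2^i}+1$ are unavoidable, while the numbers $2^{i!}+1$ are not. The next consequence confirms a speculation of Erdős (see the discussion of Problem 57 in [B]).

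**Corollary 3.** If $G$ has infinite chromatic number, then
$$\limsup_{x\to\infty}\frac1{\log x}\sum_{\ell\in\mathcal C_{\rm odd}(G),\ \ell\le x}\frac1\ell=\frac12 .$$

We also remove the loss of $k^{o(1)}$ from the Liu–Montgomery theorem. Complete graphs show that both statements below are optimal up to the constants.

**Theorem 4.** There is $c>0$ such that every graph $G$ of sufficiently large chromatic number $k$ satisfies $[\ell,ck\ell]\subseteq\mathcal C(G)$ for some $\ell\ge3$. Consequently
$$\sum_{\ell\in\mathcal C_{\rm odd}(G)}\frac1\ell\ \ge\ \frac12\log k-O(1).$$

All of these follow from one local-to-global theorem. Let $\chi_r(G)$ be the largest chromatic number of a subgraph induced by a ball of radius $r$.

**Theorem 5.** There is an absolute constant $C_0$ such that the following holds for all integers $K\ge2$ and $r\ge r_0(K)$. If no integer $\ell\ge r$ satisfies $[\ell,\ell^K]\subseteq\mathcal C(G)$, then $\chi(G)\le C_0K^2\chi_r(G)$.

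In particular, a graph of large chromatic number $k$ and sufficiently large odd girth contains all cycle lengths in some interval $[\ell,\ell^{c\sqrt k}]$. The examples in Section 5 show that the exponent cannot be raised to $k$. We do not determine its order of growth.

### Outline and notation

Section 2 shows that if induced paths are only polynomially long in terms of their diameter, then the graph can be partitioned into boundedly many classes with small components. In Section 3 we apply this to the intersection graph of the expanders of [LM], where a long induced path of small diameter would give a long interval of cycle lengths. This colours the edges whose shortest odd cycles have roughly a given length. Section 4 combines the different scales at the cost of a constant factor.

From now on, graphs are finite unless stated otherwise. We write $B(X,t)$ for the set of vertices within distance $t$ of $X$. A vertex set is *connected* if it induces a connected subgraph. **Diameters of sets and subgraphs are measured in the ambient graph.**

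## 2. Partitioning graphs with no long induced paths

The *$s$-components* of a vertex set $X$ are the classes of the equivalence relation on $X$ generated by $d(u,v)\le s$. An *$(f,s,D)$-partition* of a graph is a partition of its vertices into at most $f$ classes, all of whose $s$-components have diameter at most $D$.

**Theorem 6.** Let $K\ge1$ be an integer and let $s\ge s_0(K)$ be odd. Suppose that, for every $\rho\ge s$, every induced path in $\Lambda$ of diameter at most $\rho$ has at most $\rho^K$ vertices. Then $\Lambda$ has a $(6200K^2,s,s^2)$-partition.

This is analogous to the fact that graphs of polynomial growth have finite asymptotic dimension (see [P]). Here, however, balls may be arbitrarily large.

### 2.1. Induced paths

Let $\operatorname{ip}(\Gamma)$ be the largest number of vertices in an induced path of $\Gamma$. The power $\Gamma^t$ joins distinct vertices at distance at most $t$.

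**Lemma 2.1.** Let $t$ be odd and let $x_1\dots x_n$ be an induced path in $\Gamma^t$. Then $\Gamma$ has an induced path with at least $n$ vertices, each within distance $t/2$ of some $x_i$.

*Proof.* Join consecutive $x_i$ by geodesics. Label each vertex of their union by an index $i$ such that it is within distance $(t-1)/2$ of $x_i$, giving $x_i$ the label $i$. Vertices adjacent in $\Gamma$ have labels differing by at most one. Take a shortest $x_1$–$x_n$ path in the subgraph induced by the labelled vertices. ∎

The next lemma is Gyárfás's path argument [Gy1].

**Lemma 2.2.** If $\operatorname{ip}(\Gamma)\le n$, then $V(\Gamma)$ can be partitioned into *cells* of diameter at most $2$, arranged in a rooted forest with depths in $[0,n-1]$, so that every edge lies within a cell or joins a cell to one of its ancestors.

*Proof.* In each component choose a root cell $\{v_0\}$, and process each component $C$ that remains after deleting $v_0$.

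In general, we process a connected set $C$ together with an induced path $v_0\dots v_i$ outside $C$, in which $v_i$ is the unique vertex with a neighbour in $C$. Make $N(v_i)\cap C$ a child of the cell containing $v_i$. For each component $C'$ of $C\setminus N(v_i)$, choose $v_{i+1}$ in the new cell with a neighbour in $C'$, and recurse. A cell of depth $i+1$ yields an induced path with $i+2$ vertices. ∎

For a cell $x$, let $V_x$ be the union of $x$ and its descendants. A path leaving $V_x$ first enters a proper ancestor of $x$. Thus every nonempty connected set $C$ has a unique *top cell* $x$, which meets $C$ and satisfies $C\subseteq V_x$. The top cell of a connected subset of $C$ is $x$ or a descendant of $x$.

### 2.2. Thin sets

Call a set $Y$ *$(N,b,D)$-thin* if every connected subset of $Y$ of diameter at most $D$ is a union of at most $N$ sets of diameter at most $b$. The point of the next lemma is that the number of parts does not depend on $f$.

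**Lemma 2.3.** Let $f,K\ge1$ and $q\ge2$ be integers, and let $D\ge1$. Put
$$N=fq^K,\qquad h=fq,\qquad R=h(D+2h).$$
Suppose that $V(\Gamma)=X_1\cup\dots\cup X_f$, and that each $U_j=B(X_j,(K+2)R)$ satisfies $\operatorname{ip}(\Gamma[U_j])\le q^K$. Then $V(\Gamma)$ can be partitioned into $2K+1$ sets that are $(3N,2h+8,D)$-thin.

*Proof.* Apply Lemma 2.2 to each $\Gamma[U_j]$. Choose a representative $c(x)\in x$ for every cell of every forest.

**Step 1: one order for all the forests.** Let $A(v)$ be the set of representatives $c(x)$ of cells with $v\in V_x$, taken over all $f$ forests. Then $|A(v)|\le N$. There are positive weights satisfying
$$w(u)=1+\frac1{2N}\sum_{v:\,u\in A(v)}w(v),$$
because the linear operator on the right is nonnegative and has $\ell^1$-norm at most $1/2$. In particular, the total weight of $V_x$ is at most $2Nw(c(x))$ for every cell $x$.

Put $w^*(v)=\max\{w(u):d(u,v)\le2\}$. Fix a linear order $\succ$ on $V(\Gamma)$ such that $u\succ v$ implies $w^*(u)\ge w^*(v)$. "Largest" will refer to this order.

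For a cell $x$ of the $j$th forest, let $S_x$ consist of those $v\in V_x$ for which $B(v,3)$ is contained in $U_j$ and contains a vertex of weight at least $w(c(x))$. We need two facts.

**(a)** *$S_x$ is a union of at most $3N$ sets of diameter at most $8$.*

Indeed, at most $2N$ vertices of $V_x$ have weight at least $w(c(x))$. Each vertex of $S_x$ is within distance $3$ of one of these, or of one of the at most $N$ proper ancestors of $x$.

**(b)** *Let $C\subseteq U_j$ be connected, with top cell $x$ and largest vertex $u$. Suppose that $v\in C$, that $B(v,3)\subseteq U_j$, and that $v$ is equal or adjacent to a vertex $p\succeq u$. Then $v\in S_x$.*

Indeed, $C$ meets $x$, which has diameter at most $2$. Hence $w^*(p)\ge w^*(u)\ge w(c(x))$.

**Step 2: levels.** For $v\in U_j$, let $C_j(v)$ be the component of $\{y\in U_j:y\preceq v\}$ containing $v$. Let $\tau_j(v)\in[0,q^K-1]$ be the depth of its top cell. From the definition we get:

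**(c)** *If $u$ is the largest vertex of a connected subset of $U_j$ containing $v$, then $C_j(v)\subseteq C_j(u)$ and $\tau_j(u)\le\tau_j(v)$.*

The *level* of $v$ is the largest $\ell\in[1,K]$ for which there are an index $j$ and a neighbour $p\succ v$ with
$$d(v,X_j)\le\ell R\qquad\text{and}\qquad\lfloor\tau_j(p)/q^{\ell-1}\rfloor<\lfloor\tau_j(v)/q^{\ell-1}\rfloor .$$
Fix such a pair $(j,p)$ as the *witness* of $v$. If there is no such $\ell$, the level is $0$. Let $M_\ell$ be the set of vertices of level $\ell$.

**(d)** *The function $\lfloor\tau_j/q^\ell\rfloor$ is constant on every connected subset of $M_\ell\cap B(X_j,(\ell+1)R)$.*

For $\ell=K$ the function is zero. For $\ell<K$, a change along an edge would, by (c), give the smaller end of that edge a level greater than $\ell$.

**Step 3: $M_0$ is thin.** Let $C\subseteq M_0$ be connected, of diameter at most $D$, and choose $X_j$ meeting $C$. By (d), $\tau_j$ is constant on $C$. By (c), all the sets $C_j(v)$ with $v\in C$ then have the same top cell $x$. Applying (b) to each $C_j(v)$ gives $C\subseteq S_x$. Now use (a).

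**Step 4: a bounded rank function.** Fix $\ell\ge1$ and put $M=M_\ell$. For $u,v\in M$, write $u\gg v$ if both of the following hold:

- $u$ is the largest vertex of a connected subset of $M$ that contains $v$ and has diameter at most $D+2h$;
- every neighbour of $v$ in $\Gamma$ is $\preceq u$.

Since $v$ has a larger neighbour, $u\gg v$ implies $u\succ v$.

We claim that there is no chain $v_0\gg v_1\gg\dots\gg v_h$. Suppose there is one. The $h$ connected sets involved have a connected union of diameter at most $R$. Some $q$ of the vertices $v_1,\dots,v_h$ have the same witness index $j$, and the union lies in $B(X_j,(\ell+1)R)$. By (d), the function $e=\lfloor\tau_j/q^{\ell-1}\rfloor$ takes at most $q$ values on it.

By (c), $e(v_{i-1})\le e(v_i)$ for every $i$. If $v_i$ has witness $(j,p)$, we may add $p$ to the $i$th connected set without changing its largest vertex. Then (c) gives $e(v_{i-1})\le e(p)<e(v_i)$. So $e$ increases strictly at least $q$ times, a contradiction.

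Let $\operatorname{rk}(v)\in[0,h-1]$ be the largest number of steps in a $\gg$-chain ending at $v$. Then $u\gg v$ implies $\operatorname{rk}(v)>\operatorname{rk}(u)$.

**Step 5: $M$ is the union of two thin sets.** For $v\in M$, put
$$\phi(v)=\min_{u\in M}\big(\operatorname{rk}(u)+d_{\Gamma[M]}(u,v)\big).$$
Split $M$ according to the parity of $\phi$. Let $C$ be a connected subset of one part, of diameter at most $D$. Since $\phi$ changes by at most one along an edge, it has a constant value $t<h$ on $C$. In particular, all ranks in $C$ are at least $t$.

From each $v\in C$ there is a path in $M$ of length at most $t$ to a vertex of rank at most $t$. Stop it at the first such vertex $z(v)$, which may be $v$ itself. Let $C'$ consist of $C$ and the vertices preceding $z(v)$ on these paths. Then $C'$ is connected, and its largest vertex $u$ has rank at least $t$.

Let $C''=C'\cup\{z(v):z(v)\preceq u\}$. This is a connected subset of $M$, of diameter at most $D+2h$, with largest vertex $u$. Choose $X_j$ meeting it, so that $B(C'',3)\subseteq U_j$, and let $x$ be its top cell in the $j$th forest. For each $v\in C$ there are two cases.

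- If $z(v)\succ u$, then $z(v)\ne v$, and its predecessor on the path lies in $S_x$ by (b).
- If $z(v)\preceq u$, then $u\gg z(v)$ fails, because $\operatorname{rk}(z(v))\le t\le\operatorname{rk}(u)$. So $z(v)$ has a neighbour larger than $u$, and $z(v)\in S_x$ by (b).

Thus $C\subseteq B(S_x,h)$, and (a) finishes the proof. ∎

The next lemma makes a thin set thinner. It uses the standard ball-growing argument (compare [KST]).

**Lemma 2.4.** Let $N,Q\ge1$ and $\sigma\ge\beta:=(b+1)(2Q\log_2N+1)$. Suppose that $\Gamma$ has an $(m,5\sigma,D)$-partition and that $Y$ is $(N,b,D+4\sigma)$-thin. Then there is an $(mN/Q,b,\sigma)$-thin set $Z\subseteq Y$ such that every component of $Y\setminus Z$ has diameter at most $\beta$.

*Proof.* First consider any graph with at most $N$ vertices. Grow a ball until the next layer has at most $1/Q$ times as many vertices as the ball. This happens by radius $Q\log_2N$. Delete that layer, set the ball aside, and repeat in what remains. In total we delete at most $N/Q$ vertices, and the remaining components have diameter at most $2Q\log_2N$.

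Let $X_1,\dots,X_m$ be the given classes. Each component $P$ of $Y\cap B(X_i,2\sigma)$ has diameter at most $D+4\sigma$. So it can be partitioned into at most $N$ parts of diameter at most $b$. Apply the preceding paragraph to the graph whose vertices are these parts, two parts being adjacent if an edge joins them. We obtain a union $Z_{i,P}$ of at most $N/Q$ parts such that the components of $P\setminus Z_{i,P}$ have diameter at most $\beta-1$. Put
$$Z=\bigcup_{i,P}\big(Z_{i,P}\cap B(X_i,\sigma)\big).$$

If a connected subset of $Z$ of diameter at most $\sigma$ meets $B(X_i,\sigma)$, then it lies in a single $P$ for that $i$. Hence $Z$ is $(mN/Q,b,\sigma)$-thin.

Finally, let $v\in X_i\cap(Y\setminus Z)$. Then $v$ lies in a component $J$ of some $P\setminus Z_{i,P}$. Every neighbour of $J$ in $Y\setminus J$ lies in $B(X_i,\sigma)$, hence in $P$, hence in $Z_{i,P}$, and hence in $Z$. So the component of $v$ in $Y\setminus Z$ is contained in $J$. ∎

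**Corollary 2.5.** If $a\ge10$ is an integer and $\operatorname{ip}(\Gamma)\le2^a$, then $\Gamma$ has a $(3a^2,t,70at)$-partition for every odd $t$.

*Proof.* By Lemma 2.1 we may replace $\Gamma$ by $\Gamma^t$ and assume $t=1$. Apply Lemma 2.3 with $f=1$, $q=2$, $K=a$ and $D=|V(\Gamma)|$. It gives $2a+1$ sets that are $(3\cdot2^a,12,D')$-thin for every $D'$.

To each set apply Lemma 2.4 repeatedly, with the trivial partition, $Q=2$, and $\sigma\ge|V(\Gamma)|$ sufficiently large. Each application halves the first parameter, so after $a+2$ applications nothing remains. We obtain at most $(2a+1)(a+2)\le3a^2$ classes, whose components have diameter at most $13(4a+9)\le70a$. ∎

### 2.3. Proof of Theorem 6

**Lemma 2.6.** Let $s$ be sufficiently large in terms of $f$ and $K$. Suppose that $\Gamma$ has an $(f,s,s^3)$-partition, and that every induced path of diameter at most $2s^3$ has at most $s^{5K}$ vertices. Then $\Gamma$ has a $(6200K^2,1,s)$-partition.

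*Proof.* Let $X_1,\dots,X_f$ be the classes. Every component of $B(X_j,s/3)$ has diameter at most $2s^3$. Therefore $\operatorname{ip}(\Gamma[B(X_j,s/3)])\le s^{5K}$.

Put $a=\lceil5K\log_2s\rceil$ and $m=3fa^2$. Given $1\le\sigma\le\sqrt s$, choose an odd $t$ with $5\sigma\le t\le7\sigma$. Apply Corollary 2.5 to each $\Gamma[B(X_j,s/3)]$ and restrict the resulting partition to $X_j$. This shows that
$$\Gamma\text{ has an }(m,5\sigma,500a\sigma)\text{-partition whenever }1\le\sigma\le\sqrt s.\tag{2.1}$$

Now apply Lemma 2.3 with $q=\lceil s^{1/10}\rceil$, exponent $50K$, and $D=\sqrt s$. This is allowed because $R=O(s^{3/5})$, so that $(50K+2)R\le s/3$. We obtain $100K+1$ sets that are $(s^{6K},b,\sqrt s)$-thin, where $b=2fq+8$.

To each set apply Lemma 2.4 up to $61K$ times. In the $i$th application use $Q=mq$, $\sigma_i=\sqrt s\,(1000a)^{-i}$, and the partition (2.1). The hypotheses hold because $500a\sigma_i+4\sigma_i\le\sigma_{i-1}$ and
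$$\beta\le s^{1/5+o(1)},\qquad\sigma_i=s^{1/2-o(1)}.$$
Each application divides the first thinness parameter by $q$. After $61K$ applications that parameter is less than one, so nothing remains. We have used at most $(100K+1)\cdot61K\le6200K^2$ classes, whose components have diameter at most $s$. ∎

*Proof of Theorem 6.* Put $f=6200K^2$. We show by downward induction on $i\ge0$ that $\Lambda$ has an $(f,t,t^2)$-partition for $t=s^{2^i}$. This is trivial when $t\ge|V(\Lambda)|$.

An $(f,t^2,t^4)$-partition of $\Lambda$ is an $(f,t,t^3)$-partition of $\Lambda^t$. By Lemma 2.1, an induced path in $\Lambda^t$ of diameter at most $2t^3$ gives an induced path in $\Lambda$ with at least as many vertices and diameter at most $2t^4+t\le t^5$. So it has at most $t^{5K}$ vertices. Lemma 2.6 now gives an $(f,1,t)$-partition of $\Lambda^t$, which is an $(f,t,t^2)$-partition of $\Lambda$. ∎

## 3. Cycle lengths at one scale

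### 3.1. Gadgets

A *gadget* is a connected bipartite graph $H$ with at least three vertices, for which there are integers $a\ge6$ and $L\ge200a$ with $a\le\log^8L$ such that:

- **(G1)** any two distinct vertices are joined by paths of every length in $[a,L]$ of the parity allowed by the bipartition;
- **(G2)** for every vertex $v$, any two vertices of $H-v$ are joined in $H-v$ by a path of length at most $a$.

For each gadget fix one such pair $a=a(H)$, $L=L(H)$. By (G2), any two vertices are joined in $H$ by a path of length at most $a$.

We use the following result. It combines the Komlós–Szemerédi expander theorem with the main theorem of Liu and Montgomery [LM, Corollary 2.5 and Theorem 2.7, with $\varepsilon_2=1/10$].

> There is $\varepsilon_1>0$ such that the following holds for all sufficiently large $d$. Every graph of average degree at least $8d$ has a connected bipartite subgraph $H$, on $n$ vertices say, with minimum degree at least $d$ and with external neighbourhoods satisfying
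> $$|N_H(X)|\ge\frac{\varepsilon_1|X|}{\log^2(150|X|/d)}\qquad\text{whenever }d/20\le|X|\le n/2.$$
> Moreover, either $H$ contains $K_{\lfloor d/2\rfloor}$ with every edge subdivided once, or any two distinct vertices of $H$ are joined by paths of every length in $[\log^7n,\ n/\log^{12}n]$ of the allowed parity.

**Lemma 3.1.** There is an absolute integer $d_0$ such that every graph of average degree at least $d_0$ contains a gadget.

*Proof.* Fix a large $d$. The subdivided clique is a gadget with $a=6$ and $L=\lfloor d/2\rfloor$, since paths can be routed through further branch vertices as needed.

In the other case take $a=\lceil\log^7n\rceil$ and $L=\lfloor n/\log^{12}n\rfloor$. Only (G2) needs checking. For $d\le|X|\le n/2$, the displayed lower bound is at least $2$. So in $H-v$, such a set has at least $\varepsilon_1|X|/(2\log^2n)$ external neighbours. Balls of radius one in $H-v$ have at least $d$ vertices. Therefore balls of radius $O(\log^3n)$ have more than $n/2$ vertices, which proves (G2). ∎

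Throughout the rest of Sections 3 and 4, $K\ge2$ is fixed, $r$ is sufficiently large in terms of $K$, and $G$ satisfies the hypothesis of Theorem 5:
$$\text{no integer }\ell\ge r\text{ has }[\ell,\ell^K]\subseteq\mathcal C(G).\tag{3.1}$$

By Lemma 3.1, the edges lying in no gadget form a $d_0$-colourable graph. Delete them. At the cost of a factor $d_0$ in the chromatic number, we may therefore assume that **every edge of $G$ lies in a gadget**.

Let $g(e)$ be the length of a shortest odd cycle through the edge $e$, or $\infty$ if there is none. For an integer $g\ge r$, let $\mathcal H_g$ be the set of gadgets in $G$ containing an edge $e$ with $g(e)\le g$. Let $G_g$ be their union. Thus $G_g$ contains every edge with $g(e)\le g$.

An *ear* of a subgraph $H$ is a path with distinct ends in $H$ and with no other vertex or edge in $H$. Suppose that an odd cycle meets a connected bipartite subgraph $H$ in at least two vertices. Cutting the cycle at these vertices shows that it contains an ear whose union with $H$ is not bipartite. We call such an ear *skew*.

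**Lemma 3.2.** If $H\in\mathcal H_g$, then $a(H)\le g^{1/100}$, and every edge $e$ of $H$ has $g(e)\le2g$.

*Proof.* Let $O$ be an odd cycle of length at most $g$ through an edge of $H$. A skew ear in $O$, together with (G1), gives all odd cycle lengths in $[a+g,L]$. An edge of $H$, together with (G1), gives all even lengths in this interval. By (3.1), $L<(a+g)^K$, so $a\le(K\log(a+g))^8$. Since $g$ is large, this implies $a\le g^{1/100}$.

Now let $e\in E(H)\setminus E(O)$. Take a path in $H$ of length at most $a$ from an end of $e$ to $V(O)$. For each vertex $v$ on it, use (G2) to take another such path avoiding $v$. The union of these paths has at most $(a+1)(a+2)$ vertices, and no single vertex meets all of them. By Menger's theorem, the union contains two disjoint paths from the ends of $e$ to $V(O)$. Together with $e$ and one of the two arcs of $O$, they give an odd cycle of length at most $g+(a+1)(a+2)\le2g$. ∎

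### 3.2. From induced paths to intervals

We first need a way to find an even cycle of approximately prescribed length.

**Lemma 3.3.** Let $S$ be a connected subgraph of a graph $J$, and let $W\ge1$. Define the *weight* of a path or cycle to be its number of edges outside $S$. Suppose that every path with no internal vertex in $S$ has weight at most $W$. If $J$ has an even cycle of weight at least $W$, then it has one of weight between $W$ and $9W$.

*Proof.* Among even cycles of weight at least $W$, choose $C$ of minimum weight $w$. Suppose that $w>9W$. Measure distances along $C$ by weight. A *chord* is an ear of $C$ contained in $S$ whose ends are at positive distance.

Every chord is skew. Otherwise it gives two even cycles with positive weights summing to $w$, and the heavier one contradicts minimality.

Consecutive vertices of $S$ on $C$ are separated by weight at most $W$. So there are vertices $x_1,x_2,x_3$ of $S$ on $C$ at pairwise distance at least $2W$. Following a path in $S$ from one of them to another shows that each is at distance zero from an end of a chord. We may therefore assume that each $x_i$ is an end of a chord $Q_i$.

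Let $y_i$ be the other end of $Q_i$. One of $x_2,x_3$, say $x_2$, is at distance at least $W$ from both $x_1$ and $y_1$.

Suppose that $Q_2$ meets the interior of $Q_1$. Stop $Q_2$ at its first such vertex. The resulting tree contains three chords, joining the three pairs from $\{x_1,y_1,x_2\}$. Their total length is even, as is the length of $C$. So they cannot all be skew, a contradiction.

Thus $Q_1$ and $Q_2$ are internally disjoint. Form a cycle from these two chords and arcs of $C$ as follows.

- If they share an end, use the arc between their other ends that avoids the shared end.
- If their four ends are distinct and alternate around $C$, use the arcs $x_1x_2$ and $y_1y_2$ that avoid the other two ends.
- Otherwise, use the two disjoint arcs that join an end of $Q_1$ to an end of $Q_2$.

This cycle is even, because it uses exactly two skew ears. It contains an arc from $x_2$ to $x_1$ or $y_1$, so its weight is at least $W$. It omits an arc of positive weight. This contradicts minimality. ∎

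Let $\Lambda_g$ be the graph on $\mathcal H_g$ in which two gadgets are adjacent if they share a vertex. The idea of adjusting a cycle along a chain of gadgets comes from [LM]. Here we use a single chain to produce cycles throughout a polynomial range of lengths.

**Lemma 3.4.** For $\rho\ge g\ge r$, every induced path in $\Lambda_g$ of diameter at most $\rho$ has at most $\rho^{12K}$ vertices.

*Proof.* We may assume that $\rho$ is an integer. Put $\Delta=\rho^2$ and $A=g^{1/100}$. Suppose that $H_1\dots H_n$ is such a path with $n>\rho^{12K}\ge\Delta^{5K+2}$. Write $a_i=a(H_i)\le A$. Any two vertices of $\bigcup H_i$ are at distance at most $(\rho+1)A\le\Delta$ in $G$. We will show that $[\Delta^5,\Delta^{5K}]\subseteq\mathcal C(G)$, contradicting (3.1).

**Step 1: a flexible path.** Choose a maximal set $I\subseteq[1,n]$ with no two consecutive integers, greedily in decreasing order of $a_i$. Then $|I|\ge n/3$. Between successive elements $i<i'$ of $I$ there are one or two gadgets, each with parameter at most $\max(a_i,a_{i'})$. Within their union, take a shortest path from $H_i$ to $H_{i'}$. This *connector* has length at most $2(a_i+a_{i'})$.

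Since $H_1\dots H_n$ is induced, the selected gadgets are pairwise disjoint, and so are the connectors. A connector meets the selected gadgets only at its ends.

For each $i\in I$ other than the first and last, join the two connector ends in $H_i$ by a path $P_i\subseteq H_i$ of length $a_i$ or $a_i+1$. We obtain a path $P$ of length at least $n/3-1$ with $V(P)\cap V(H_i)=V(P_i)$. Every subpath of $P$, of length $p$ say, satisfies
$$p\le6\sum a_i+12A,\tag{3.2}$$
where the sum is over the paths $P_i$ that it contains.

**Step 2: stretching a cycle.** Let $C$ be a cycle of length $c\ge\Delta^5/24$ with at most $\sigma=5\Delta^3$ edges outside $P$. Then $C\cap P$ consists of at most $\sigma$ paths, and $C$ has at most $\sigma$ vertices outside $P$.

Call $i$ *free* if $P_i\subseteq C$ and $H_i$ contains no other vertex of $C$. By (3.2),
$$\sum_{i\text{ free}}a_i\ \ge\ \frac{c-\sigma-12A\sigma}{6}-A\sigma\ \ge\ \frac c7 .$$
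By (G1), each free $P_i$ can be lengthened, independently of the others, by any even amount up to $198a_i$. So every integer in $[c,29c]$ of the same parity as $c$ is a cycle length.

**Step 3: approximate cycles of both parities.** Let $t\in[\Delta^5,\Delta^{5K}]$ and put $W=\lfloor t/11\rfloor$. Take a subpath $P'$ of $P$ of length $3W\Delta^2$. Mark every $W$th vertex of $P'$, including both ends.

Let $Q$ be a geodesic in $G$ joining the ends of $P'$. It has length at most $\Delta$. So two consecutive visits of $Q$ to $P'$ are the ends of a subpath $P''\subseteq P'$ of length at least $3W\Delta$. The corresponding part of $Q$ closes $P''$ into a cycle $C_0$.

Let $Q'$ be a geodesic from an end of $P''$ to a middle vertex of $P''$. In the same way, $Q'$ contains an ear of $C_0$ whose ends are at distance at least $3W/2-1$ along $C_0$. Among this ear and the two arcs between its ends, two have the same parity. They form an even cycle of length at least $3W/2-1$.

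Let $S$ be the union of $Q'$ and geodesics from the first marked vertex to all the others, using $Q$ for the last. Then $S$ is connected and has at most $4\Delta^3$ edges. The even cycle just found has at least $W$ edges outside $S$. Since $S$ contains all marked vertices, Lemma 3.3 applies to $J=P'\cup S$. It gives an even cycle $C_1$ of length between $W$ and $10W$, with at most $4\Delta^3$ edges outside $P$.

The cycle $C_1$ contains an edge of $P$. By Lemma 3.2, it therefore has a skew ear of length at most $2g$. With the longer arc of $C_1$, this ear forms an odd cycle $C_2$ of length between $W/2$ and $11W$, with at most $5\Delta^3$ edges outside $P$.

One of $C_1,C_2$ has the parity of $t$, and its length lies in $[t/24,t]$. Step 2 gives $t\in\mathcal C(G)$. ∎

Put $F=6200(48K)^2$.

**Corollary 3.5.** For every $g\ge r$, the graph $G_g$ has an $(F,g^{1/5},g^{2/3})$-partition.

*Proof.* Choose an odd $s$ with $g^{1/4}\le s\le g^{1/4}+2$. If $\rho\ge s$, then $\rho^4\ge g$. So Lemma 3.4 shows that $\Lambda_g$ satisfies the hypothesis of Theorem 6 with exponent $48K$. Take an $(F,s,s^2)$-partition of $\Lambda_g$.

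For each vertex $v$ of $G_g$, choose $H_v\in\mathcal H_g$ containing $v$, and give $v$ the class of $H_v$. This partition has the required properties because
$$d_{\Lambda_g}(H_u,H_v)\le d_{G_g}(u,v)+1,\qquad d_{G_g}(u,v)\le\big(d_{\Lambda_g}(H_u,H_v)+1\big)g^{1/100}.\qquad∎$$

## 4. Combining the scales

Put $g_j=2^jr$. Define
$$E_0=\{e:g(e)\le g_0\},\qquad E_j=\{e:g_{j-1}<g(e)\le g_j\}\quad(j\ge1).$$
We identify an edge set with the graph it forms.

**Lemma 4.1.** For every $j$, we have $\chi(E_j\cup E_{j+1})\le F\chi_r(G)$.

*Proof.* We may assume that $G$ has an edge, so $\chi_r(G)\ge2$. Apply Corollary 3.5 with $g=g_{j+1}$. It suffices to colour the restriction of $E_j\cup E_{j+1}$ to a set of diameter at most $g^{2/3}$ with $\chi_r(G)$ colours.

For $j=0$, such a set lies in a ball of radius $r$. For $j\ge1$, colour by the parity of the distance in $G$ from one vertex of the set. A monochromatic edge $e$ would satisfy $g(e)\le2g^{2/3}+1<g/4=g_{j-1}$, so it cannot belong to $E_j\cup E_{j+1}$. ∎

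It remains to show that different scales interact only sparsely. We use two observations. First,
$$g(e')\le g(e)+c\quad\text{if $e$ and $e'$ lie on a common cycle of length $c$.}\tag{4.1}$$
Indeed, let $O$ be a shortest odd cycle through $e$. Either $e'$ lies on $O$, or the common cycle contains an ear of $O$ through $e'$. One arc of $O$ closes this ear into an odd cycle.

Second, let $T\subseteq E(G_g)$. Then:

> **(4.2)** One can delete at most $3Fg^{-1/5}|T|$ edges from $T$ so that every remaining component has diameter at most $2g^{2/3}$ in $G$.

To see this, take the partition from Corollary 3.5 and a uniformly random integer $i\in[0,g^{1/5}/3]$. For each class $X$, delete the edges leaving the ball $B(X,i)$ of $G_g$. Each edge is deleted for at most $F$ values of $i$. A remaining component that meets $X$ stays within distance $i$ of a single $g^{1/5}$-component of $X$.

Remove one residue class modulo $3$ from the nonnegative integers. Call the remaining maximal runs of consecutive integers *bands*. For a band $J$, put $E_J=\bigcup_{j\in J}E_j$.

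**Lemma 4.2.** For any choice of the removed residue class, let $T=\bigcup_JT_J$, where each $T_J\subseteq E_J$ is a forest. Then $|E(T)|\le(1+\frac1{200})|V(T)|$.

*Proof.* For each band $J$, apply (4.2) with $g=g_{\max J}$ to the edges of $T$ in $J$ and all lower bands. The total number of edges deleted is at most
$$|E(T)|\sum_{j\ge0}3Fg_j^{-1/5}\le|E(T)|/201.$$
It suffices to show that the remaining graph is a forest.

Suppose it contains a cycle $C$, and let $J$ be the highest band used by $C$. Since $T_J$ is a forest, $C$ also uses a lower band. Write $J=\{j-1,j\}$ and $g=g_j$. The edges of $C$ in $T_J$ have $g(e)>g/4$, and its other edges have $g(e)\le g/8$.

Take a breadth-first search tree in $G$ rooted at a vertex of $C$. The cycle $C$ is the sum modulo $2$ of the fundamental cycles of its non-tree edges. Each of these has length at most $4g^{2/3}+1<g/16$.

By (4.1), fundamental cycles arising from edges in $T_J$ contain only edges with $g(e)>3g/16$. The others contain only edges with $g(e)<3g/16$. Consequently $E(C)\cap T_J$ is itself a sum of cycles. It is nonempty and lies in a forest, which is impossible. ∎

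For $v\in S\subseteq V(G)$, call $j$ *heavy for $(v,S)$* if at least eight vertices of $S$, counting $v$, are within distance two of $v$ in $E_j$.

**Lemma 4.3.** Every nonempty $S\subseteq V(G)$ contains a vertex $v$ such that any two heavy indices for $(v,S)$ differ by at most one.

*Proof.* Otherwise every $v\in S$ has two heavy indices differing by at least two. Some residue class modulo $3$ avoids both indices for at least $|S|/3$ vertices. Define the bands by removing this class. Each of these vertices then has heavy indices in two different bands.

Fix a band $J$. For each $v\in S$ with a heavy index in $J$, choose paths of length at most two in $E_J$ from $v$ to seven other vertices of $S$. Let $T_J$ be a spanning forest of the union of all these paths, with the same components. Put $T=\bigcup_J T_J$.

Let $\mu(v)$ be the number of forests $T_J$ containing $v$, and put
$$I=\sum_{v\in S}\mu(v),\qquad I'=\sum_{v\in S}\max(\mu(v)-1,0).$$
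Then $|V(T)|\le15I$. Also $I'\ge|S|/3$, so $I\le I'+|S|\le4I'$.

Each component of each $T_J$ contains at least eight vertices of $S$. So the forests have at most $I/8$ components in total. Therefore
$$|E(T)|-|V(T)|\ \ge\ I'-I/8\ \ge\ I/8\ \ge\ |V(T)|/120,$$
contradicting Lemma 4.2. ∎

*Proof of Theorem 5.* Apply Lemma 4.3 repeatedly to order the vertices $v_1,\dots,v_n$, choosing $v_i$ for the set $\{v_1,\dots,v_i\}$. Call $v_i$ *$j$-heavy* if $j$ is heavy for $(v_i,\{v_1,\dots,v_i\})$, and *$j$-light* otherwise. For every vertex $v$ there is an integer $b(v)\ge0$ such that $v$ is $j$-light for all $j\notin\{b(v),b(v)+1\}$.

Every vertex has at most seven $j$-light neighbours in $E_j$. If it had eight, the last of them would be $j$-heavy.

Say that an edge of $E_j$ has *type* $0$, $1$ or $2$ according to its number of $j$-heavy ends.

- **Type 0.** In each $E_j$, these edges have maximum degree at most seven, so they split into seven forests. Splitting also by $j$ modulo $3$ gives $21$ graphs, and Lemma 4.2 applies to all their subgraphs. So any $m$ vertices span at most $22m$ edges of type 0.
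- **Type 1.** Each vertex is the heavy end of at most $14$ such edges. So any $m$ vertices span at most $14m$ of them.
- **Type 2.** The values of $b$ at the two ends differ by at most one. Split the vertices by the parity of $b$. Within either part, each component has a constant value $b$, and its edges lie in $E_b\cup E_{b+1}$. By Lemma 4.1, the type 2 edges form a $2F\chi_r(G)$-colourable graph.

Types 0 and 1 together form a $72$-degenerate graph, which is $73$-colourable. The edges with $g(e)=\infty$ form a bipartite graph. Take the product of these colourings and restore the edges deleted in Section 3.1. The original graph satisfies
$$\chi(G)\le d_0\cdot2\cdot73\cdot2F\chi_r(G)=C_0K^2\chi_r(G).\qquad∎$$

## 5. Consequences

We use the following lemma of Gao, Huo and Ma [GHM, Lemma 3.2].

> Let $H$ be a connected non-bipartite graph of minimum degree at least three, containing a cycle of length $c$. For every partition of $V(H)$ into nonempty sets $A$ and $B$, there are paths of all lengths in $[1,c-1]$ with one end in $A$ and the other in $B$.

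The next argument also follows [GHM]. Write $c(H)$ for the length of a longest cycle in $H$.

**Lemma 5.1.** For any graph $G$ and any $r\ge1$ with $\chi_r(G)\ge7$, there is a connected subgraph $H$ such that
$$c(H)\ge\chi(H)\ge\chi_r(G)/2\qquad\text{and}\qquad[2r+1,c(H)]\subseteq\mathcal C(G).$$

*Proof.* Some breadth-first search tree has a layer, at depth at most $r$, of chromatic number at least $\lceil\chi_r(G)/2\rceil\ge4$. Let $H$ be a critical subgraph of this layer with the same chromatic number. Its minimum degree is at least $\chi(H)-1\ge3$, so $c(H)\ge\chi(H)$.

Let the lowest common ancestor of $V(H)$ lie $h\le r$ levels above the layer. Let $A$ consist of the vertices of $H$ below one of its children, chosen so that $A\neq\emptyset$, and let $B=V(H)\setminus A$. Every tree path from $A$ to $B$ has length $2h$ and is internally disjoint from $H$. The quoted lemma now gives all cycle lengths in $[2h+1,2h+c(H)-1]$. ∎

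**Proof of Theorem 1.** Put $K=\lceil2/\varepsilon\rceil$ and $r=\lceil k^{1/K}\rceil$. If $[\ell,\ell^K]\subseteq\mathcal C(G)$ for some $\ell\ge r$, take $L=\ell^K\ge k$.

Otherwise, Theorem 5 and Lemma 5.1 give $[2r+1,L]\subseteq\mathcal C(G)$ with $L=k/(2C_0K^2)$. For large $k$ we have $2r+1\le L^\varepsilon$. ∎

**Proof of Theorem 2.** Suppose that (3) holds; necessarily $C>1$. Apply Theorem 1 with $\varepsilon=1/C$, and with $k$ large enough to ensure $L\ge\sigma_1$. If $\sigma_i\le L<\sigma_{i+1}$, then $\sigma_i>L^{1/C}$, so $\sigma_i\in\mathcal C(G)$. This proves (1).

By the de Bruijn–Erdős theorem, a graph of infinite chromatic number has finite subgraphs of arbitrarily large chromatic number. Applying (1) to every tail of the sequence gives (2).

For the converse we use Schrijver's graphs [S]. For $k\ge3$, take as vertices the $m$-subsets of $\mathbb Z_{2m+k-2}$ with no two cyclically consecutive elements, and join disjoint sets. This graph has chromatic number $k$, and its number of vertices is
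$$\frac{2m+k-2}{m+k-2}\binom{m+k-2}{k-2}\le2(m+1)^{k-2}.$$
If two sets $A,A'$ have a common neighbour, then $|A\setminus A'|\le k-2$. So a cycle of length $2t+1$ requires $t(k-2)\ge m$. Taking $m=kg$ with $g$ large, all odd cycle lengths lie in $[g+1,g^{k-1}]$.

If (3) fails, then for every $k$ there are arbitrarily large $i$ with $\sigma_{i+1}>\sigma_i^{k-1}$. Taking $g=\sigma_i$ gives a $k$-chromatic graph that avoids the whole sequence. So (1) fails. The disjoint union of these graphs over all $k$ shows that (2) fails. ∎

**Proof of Corollary 3.** For each $\varepsilon>0$, Theorem 1 and the de Bruijn–Erdős theorem give arbitrarily large $L$ with $[L^\varepsilon,L]\subseteq\mathcal C(G)$. The reciprocals of the odd integers in this interval sum to $\frac12(1-\varepsilon)\log L-O(1)$. The upper bound $1/2$ is trivial. ∎

For Theorem 4 we also need short cycles. The next lemma uses the connection between depth-first search and online colouring from [DKV].

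**Lemma 5.2.** If $H$ is connected and contains a cycle, then for every $\theta\ge1$,
$$\chi(H)\le2\Big(\theta+1+\frac{c(H)}{\theta}\chi_2(H)\Big).$$

*Proof.* In a depth-first search tree, every edge of $H$ joins a vertex to an ancestor fewer than $c(H)$ levels above it. Divide the tree into slabs of $c(H)$ consecutive levels. Using two palettes alternately, it suffices to colour one slab with half the stated number of colours.

Let $A(v)$ be the set of neighbours of $v$ among its ancestors in the slab. The vertices with $|A(v)|\le\theta$ can be coloured greedily with at most $\theta+1$ colours.

Process the other vertices of the slab from the top down. Make $v$ a *leader*, assigned to itself, if $A(v)$ is disjoint from $A(u)$ for every leader $u$ above it. Otherwise assign $v$ to a leader $u$ above it with $A(u)\cap A(v)\ne\emptyset$. Every vertex is within distance two of its leader.

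A downward path in the slab contains at most $c(H)/\theta$ leaders. Index each leader by the number of leaders above it, and give each assigned vertex the index of its leader. Adjacent vertices with the same index have the same leader, since both leaders lie on one downward path. So each component of an index class lies in a ball of radius two, and each index class needs at most $\chi_2(H)$ colours. ∎

**Proof of Theorem 4.** Put $K=11$ and $r=\lceil k^{1/10}\rceil$. An interval $[\ell,\ell^{11}]$ with $\ell\ge r$ contains $[\ell,k\ell]$, so we may assume that $\mathcal C(G)$ contains no such interval. Theorem 5 and Lemma 5.1 then give a subgraph $H$ with
$$c(H)\ge\chi(H)=\Omega(k)\qquad\text{and}\qquad[2r+1,c(H)]\subseteq\mathcal C(G).$$

If $c(H)\ge(2r+1)k$, we are done. Otherwise $c(H)=O(k^{11/10})$. Lemma 5.2 with $\theta=k^{9/10}$ gives $\chi_2(H)=\Omega(k^{4/5})$. Lemma 5.1, applied to $H$ with radius two, then gives $[5,2r]\subseteq\mathcal C(G)$. Hence $[5,c(H)]\subseteq\mathcal C(G)$, and we may take $\ell=5$.

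Summing over the odd integers in $[\ell,ck\ell]$ gives the bound on the harmonic sum. ∎

## References

[B] T. F. Bloom, *Erdős Problems*, Problem 57, erdosproblems.com/57.

[DKV] A. A. Diwan, S. Kenkre and S. Vishwanathan, Circumference, chromatic number and online coloring, *Combinatorica* 33 (2013); arXiv:0809.1710.

[GHM] J. Gao, Q. Huo and J. Ma, A strengthening on odd cycles in graphs of given chromatic number, *SIAM J. Discrete Math.* 35 (2021), 2317–2327.

[Gy1] A. Gyárfás, Problems from the world surrounding perfect graphs, *Zastos. Mat.* 19 (1987), 413–441.

[Gy2] A. Gyárfás, Graphs with $k$ odd cycle lengths, *Discrete Math.* 103 (1992), 41–48.

[KST] H. A. Kierstead, E. Szemerédi and W. T. Trotter, On coloring graphs with locally small chromatic number, *Combinatorica* 4 (1984), 183–185.

[KSV] A. Kostochka, B. Sudakov and J. Verstraëte, Cycles in triangle-free graphs of large chromatic number, *Combinatorica* 37 (2017), 481–494.

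[LM] H. Liu and R. Montgomery, A solution to Erdős and Hajnal's odd cycle problem, *J. Amer. Math. Soc.* 36 (2023), 1191–1234.

[M] R. Montgomery, Recent progress in graph theory using expansion, arXiv:2607.26049.

[P] P. Papasoglu, Polynomial growth and asymptotic dimension, arXiv:2107.01972.

[S] A. Schrijver, Vertex-critical subgraphs of Kneser graphs, *Nieuw Arch. Wisk.* 26 (1978), 454–461.

[SV] B. Sudakov and J. Verstraëte, Cycles in sparse graphs II, arXiv:1010.5309.
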